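# Self-similar blow-up for cubic Dirac equations in three space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cubic Dirac equations have served as models of self-interacting fermions since the 1950s. Small smooth solutions in three space dimensions are global, but the fate of large ones has been unclear. We prove that they can break down. For the Kerr nonlinearity, and for the Lorentz invariant two-flavour Thirring and Nambu–Jona-Lasinio nonlinearities, we construct smooth compactly supported solutions that blow up at a single point, for every mass. The same holds after adding a Soler term, for all mixing parameters in an interval outside a discrete set.

The proof takes the sonic point viewpoint of Guo, Hadžić and Jang for the Einstein–Euler system, with the backward light cone as the sonic hypersurface. Its ingredients are a monotonicity lemma, a transversality property of the solutions that are analytic across the cone, and a two-parameter shooting argument. A final truncation localises the profile and restores the mass.

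## 1. Introduction

We study the cubic Dirac equation on $\mathbb R^{1+3}$,
$$
i\partial_t\psi=-i\alpha\cdot\nabla\psi+m\beta\psi-\varsigma\,\mathcal N(\psi),\qquad m\in\mathbb R,\quad \varsigma=\pm1. \tag{1.1}
$$
The unknown $\psi=(\psi_1,\dots,\psi_\nu)$ consists of $\nu\in\{1,2\}$ four-component spinors, called flavours. With $\sigma_k$ the Pauli matrices,
$$
\alpha_k=\begin{pmatrix}0&\sigma_k\\ \sigma_k&0\end{pmatrix},\qquad \beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad \Pi_k=\begin{pmatrix}0&iI\\-iI&0\end{pmatrix}\otimes\sigma_k .
$$
The last factor of $\Pi_k$ acts on the flavour index when $\nu=2$. We write $\langle\cdot,\cdot\rangle$ for the Hermitian product on $\mathbb C^{4\nu}$ and take
$$
\mathcal N(\psi)=\frac{\gamma}{\nu}\langle\psi,\beta\psi\rangle\beta\psi+(1-\gamma)\,\mathcal N_0(\psi),\qquad \gamma<1. \tag{1.2}
$$
The first term is the Soler nonlinearity [So]. The coupling $\mathcal N_0$ is one of the following, with summation over $k$:
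$$
\begin{aligned}
&\text{Kerr }(\nu=1):&&\mathcal N_0=|\psi|^2\psi,\\
&\text{Thirring [Th] }(\nu=2):&&\mathcal N_0=\tfrac12\big(|\psi|^2-\langle\psi,\alpha_k\psi\rangle\alpha_k\big)\psi,\\
&\text{Nambu–Jona-Lasinio [NJL] }(\nu=2):&&\mathcal N_0=\tfrac12\big(\langle\psi,\beta\psi\rangle\beta+\langle\psi,\Pi_k\psi\rangle\Pi_k\big)\psi .
\end{aligned}
$$
All these equations are Hamiltonian, are invariant under $\psi\mapsto e^{i\vartheta}\psi$, and conserve the charge $\|\psi\|_{L^2}^2$. The last two families are Lorentz invariant.

For $m=0$ the equation is invariant under $\psi\mapsto \mu^{1/2}\psi(\mu t,\mu x)$, so the critical space is $\dot H^1$. Local well-posedness above this regularity goes back to Escobedo and Vega [EV]. Global existence for small data at critical regularity was obtained for models of this type in [MNNO, BH, BC]. For large data the conservation laws give little help, since the charge is supercritical and the energy is unbounded in both directions. In one space dimension the Thirring and Soler models are globally well posed [De, Hu], and self-similar blow-up has been ruled out [HP]. Whether a gauge invariant Hamiltonian Dirac equation on $\mathbb R^{1+3}$ can form singularities has, to our knowledge, remained open.

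The paper has two parts. In the first (Sections 3–6) we construct self-similar solutions of the massless equation.

**Theorem 1.1 (Existence of self-similar solutions).** *For each of the three couplings there is a set $\Gamma\subset(-\infty,1)$, with $0\notin\Gamma$ and no accumulation point in $(-\infty,1)$, for which the following holds. Let $\gamma\in(-\infty,1)\setminus\Gamma$, $\varsigma=\pm1$ and $m=0$. There are real numbers $\kappa_j\ne0$ and real-analytic maps $\Phi_j:\mathbb R^3\to\mathbb C^{4\nu}$, $j\in\mathbb N$, such that*
$$
\psi(t,x)=\tau^{-\frac12+i\kappa_j}\,\Phi_j(x/\tau),\qquad \tau=-t>0,
$$
*solves (1.1). Moreover $0<|\Phi_j(0)|\to\infty$, and $|y|^{1/2}|\Phi_j(y)|$ has a positive limit as $|y|\to\infty$.*

These solutions have infinite charge. In the second part (Section 7) we truncate them and allow a nonzero mass.

**Theorem 1.2 (Blow-up from smooth data).** *Let $\gamma,\varsigma$ be as in Theorem 1.1, let $(\kappa,\Phi)$ be one of the profiles constructed there, and let $m\in\mathbb R$. For every sufficiently small $\tau_0>0$ there are data $\psi(-\tau_0)\in C_c^\infty(\mathbb R^3)$ whose solution is smooth on $([-\tau_0,0]\times\mathbb R^3)\setminus\{(0,0)\}$ and satisfies*
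$$
\sup_{|y|\le2}\big|\tau^{\frac12-i\kappa}\psi(-\tau,\tau y)-\Phi(y)\big|\le C\tau^{1/2},\qquad 0<\tau\le\tau_0 .
$$
*In particular $|\psi(t,0)|\to\infty$ as $t\to0^-$. The data obey $\|\psi(-\tau_0)\|_{H^s}\le C\tau_0^{1-s}$ for $0\le s<1$.*

The theorems cover the three pure models, $\gamma=0$, and values of $\gamma$ arbitrarily close to $1$. They do not cover the pure Soler model $\gamma=1$, where the singular solution on which we rely ceases to exist. They also say nothing about Lorentz invariant models with a single flavour.

The blow-up results for nonlinear Dirac equations that we know of concern nonlinearities without gauge invariance [DO]. Our sonic point viewpoint comes from the work of Guo, Hadžić and Jang on naked singularities [GHJ], whose outline resembles ours. One launches analytic solutions from the sonic point, connects them to a regular centre by shooting and a monotonicity identity, continues to the far field, and truncates.

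Here smoothness across the cone is a complex condition, so two parameters are needed. The second is the phase exponent $\kappa$, a device used for complex scalar fields by Hirschmann and Eardley [HE]. We shoot close to a singular static solution, as in the Hunter solutions of the Euler–Poisson system [Hun, Sa] and the heat flow profiles of [CRS]. The treatment of unstable modes in Section 7 follows Donninger [Do].

Section 2 gives an overview of the argument.

## 2. Methodology and outline

### 2.1. Formulation of the problem (Section 3)

Let $r=|x|$, $\hat x=x/r$ and $\sigma_r=\sigma\cdot\hat x$. We call a field *radial* if
$$
\psi_a=\begin{pmatrix}f(t,r)\,\xi_a\\ i\,g(t,r)\,\sigma_r\xi_a\end{pmatrix},\qquad f,g\in\mathbb C. \tag{2.1}
$$
For $\nu=1$, $\xi_1\in\mathbb C^2$ is a fixed unit vector, and (2.1) is the classical ansatz of [So]. For $\nu=2$, the vectors $\xi_1,\xi_2$ are the columns of $i\sigma_2$, which is the singlet pairing used for instance in [FSY]. The field is smooth at $r=0$ if $f$ and $g$ extend to smooth even and odd functions of $r$.

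Put $A=r(f+ig)$ and $B=r(f-ig)$. Lemma 3.1 reduces (1.1) to
$$
\begin{aligned}
(\partial_t+\partial_r)A&=\big(\tfrac1r-im\big)B+\tfrac{i\varsigma}{r^2}F(A,B),\\
(\partial_t-\partial_r)B&=-\big(\tfrac1r+im\big)A+\tfrac{i\varsigma}{r^2}F(B,A),
\end{aligned}\tag{2.2}
$$
where
$$
F(A,B)=(1-\gamma)\big(p|A|^2+(1-p)|B|^2\big)A+\gamma\operatorname{Re}(A\bar B)B .
$$
Here $p=\frac12$ for the Kerr coupling and $p=0$ for the other two. Conjugating $(A,B)$ preserves smoothness and changes $(\varsigma,m)$ to $(-\varsigma,-m)$. We therefore set $\varsigma=1$ from now on.

For $m=0$ we seek solutions $(A,B)=\tau^\lambda(a,b)(\rho)$, with $\rho=r/\tau$ and $\lambda=\frac12+i\kappa$. They satisfy
$$
\begin{aligned}
(\rho+1)a'&=\lambda a+\frac b\rho+\frac{i}{\rho^2}F(a,b),\\
(\rho-1)b'&=\lambda b-\frac a\rho+\frac{i}{\rho^2}F(b,a).
\end{aligned}\tag{2.3}
$$
The point $\rho=1$, which represents the backward light cone of the origin, is the *sonic point*.

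The polynomial $2c-1+\gamma(1-c^2)$ has degree at most two and takes the values $-3,\ \gamma-1,\ 1$ at $c=-1,0,1$. It therefore has exactly one zero in $[-1,1]$, which is simple and lies in $(0,1)$. Call it $c_*=\cos\theta_*$, with $0<\theta_*<\frac\pi2$, and let $N_*=\frac12\tan\theta_*$. For $\kappa=0$, system (2.3) has the *far-field solution*
$$
a_*=\sqrt{N_*\rho}\;e^{i\theta_*/2},\qquad b_*=\bar a_* . \tag{2.4}
$$
It corresponds to a static field of size $r^{-1/2}$, which is smooth across the cone and singular at the centre. Note that $N_*\to\infty$ as $\gamma\to1$.

### 2.2. The sonic point analysis (Section 4)

Modulo a constant phase, the solutions of (2.3) near (2.4) form a four-dimensional space, counting $\kappa$. Those that are analytic at the sonic point form a surface $\mathcal A$ in it. The main task is to show that $\mathcal A$ is transverse to the relevant directions at the centre. For $\gamma=0$ we read this off the Taylor coefficients in Appendix A. Analytic dependence on $\gamma$ then gives it outside a discrete set $\Gamma$.

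### 2.3. The centre connection (Section 5)

By the monotonicity lemma, a regular solution with a large central value spirals toward (2.4). Changing the central value rotates the spiral, and changing $\kappa$ translates it. We adjust both until the solution lies on $\mathcal A$.

**Theorem 2.1.** *Let $\gamma\in(-\infty,1)\setminus\Gamma$. There are $\delta>0$, sequences $\varepsilon_j\to0^+$ and $0\neq\kappa_j\to0$, and analytic solutions $(a_j,b_j)$ of (2.3) on $(0,1+\delta]$ with $\kappa=\kappa_j$. The associated fields are analytic at the centre, where $f=\varepsilon_j^{-1/2}$. Up to constant phases, $(a_j,b_j)\to(a_*,b_*)$ uniformly on $[\frac12,1+\delta]$.*

### 2.4. The far-field connection and the truncation (Sections 6 and 7)

Beyond the sonic point the system is regular up to and including $\rho=\infty$, which gives Theorem 1.1. In similarity variables the mass term is exponentially small, and we absorb it by correcting the data in finitely many directions. Outside a cone, the flux of charge controls the solution.

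## 3. The radially symmetric Dirac equation

### 3.1. The reduction

**Lemma 3.1.** *Equation (1.1) preserves radial fields and reduces on them to (2.2). Solutions of (2.2) satisfy*
$$
(\partial_t+\partial_r)|A|^2+(\partial_t-\partial_r)|B|^2=0. \tag{3.1}
$$

*Proof.* The operator $-i\alpha\cdot\nabla$ acts on (2.1) by $(f,g)\mapsto(g_r+2g/r,\,-f_r)$. This gives the linear massless part of (2.2). The matrices $\beta$, $\hat x\cdot\alpha$ and, for $\nu=2$, $\hat x\cdot\Pi$ send $(A,B)$ to
$$
(B,A),\qquad (A,-B),\qquad (iB,-iA),
$$
respectively. For the last formula, note that $\sigma_k$ acting on the flavour index replaces $\xi_a$ by $-\sigma_k\xi_a$.

Next,
$$
|\psi|^2=\nu\,\frac{|A|^2+|B|^2}{2r^2},\qquad \langle\psi,\beta\psi\rangle=\nu\,\frac{\operatorname{Re}(A\bar B)}{r^2}.
$$
For $\nu=2$ the sum over flavours is a trace, and $\operatorname{tr}(\sigma_k\sigma_r)=2\hat x_k$ gives
$$
\langle\psi,\alpha_k\psi\rangle=\hat x_k\frac{|A|^2-|B|^2}{r^2},\qquad \langle\psi,\Pi_k\psi\rangle=2\hat x_k\frac{\operatorname{Im}(A\bar B)}{r^2}.
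$$
Hence both two-flavour couplings act by $r^{-2}(|B|^2A,\,|A|^2B)$, and (2.2) follows. For (3.1), multiply the two equations by $\bar A$ and $\bar B$ and add the real parts. ∎

### 3.2. The monotonicity lemma

Consider a time-independent solution of (2.2) with $m=0$ and $B=\bar A$, and write $z$ for the radius. Let $A=\sqrt{zN}\,e^{i\theta/2}$, and let a dot denote $z\partial_z$. Then
$$
\dot\theta=2Nh-2\sin\theta,\qquad \dot N=N\big(2\cos\theta-1+2\gamma N\sin\theta\cos\theta\big), \tag{3.2}
$$
where $h=1-\gamma\sin^2\theta>0$. The point $(\theta_*,N_*)$ is an equilibrium, because $h(\theta_*)=2c_*$. This verifies (2.4). Define
$$
V(\theta)=-\int_0^\theta\frac{2\sin\vartheta\,(2\cos\vartheta-h(\vartheta))}{h(\vartheta)^2}\,d\vartheta,\qquad \mathcal E=\frac{\dot\theta^2}{2h}+V(\theta).
$$

**Lemma 3.2 (Monotonicity).** *Along (3.2) we have $\dot{\mathcal E}=-\dot\theta^2/h$. Suppose that $\theta,N>0$ for small $z$ and $(\theta,N)\to(0,0)$ as $z\to0$. Then the solution exists for all $z>0$ and converges to $(\theta_*,N_*)$. The eigenvalues of this equilibrium are $\ell$ and $\bar\ell$, where*
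$$
\ell=-\tfrac12+i\omega,\qquad \omega^2=2\big(c_*+c_*^{-1}-1\big)-\tfrac14>0,\qquad\omega>0 .
$$

*Proof.* Eliminating $N$ from (3.2) gives
$$
\ddot\theta=-\dot\theta+2\sin\theta\,(2\cos\theta-1)+\frac{\gamma\sin\theta\cos\theta}{h}\big(4\sin^2\theta-\dot\theta^2\big).
$$
Multiplication by $\dot\theta/h$ yields the identity for $\mathcal E$.

The function $V$ decreases on $(0,\theta_*)$ and increases on $(\theta_*,\pi)$. Also $V(0)=0$ and $V(\pi)=\int_0^\pi 2h^{-1}\sin\vartheta\,d\vartheta>0$. Our solution has $\mathcal E\to0$ as $z\to0$ and $\theta$ nonconstant, so $\mathcal E<0$ for $z>0$. Thus $\theta$ stays in $(0,\pi)$, and $\dot\theta$ and $N$ stay bounded. By LaSalle's principle the solution converges to the only equilibrium in this range with negative energy, which is $\theta_*$.

The linearised equation is $\ddot\vartheta+\dot\vartheta+h(\theta_*)V''(\theta_*)\vartheta=0$. Using $h(\theta_*)=2c_*$ and $\gamma\sin^2\theta_*=1-2c_*$, we find
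$$
h(\theta_*)V''(\theta_*)=\frac{2\sin^2\theta_*\,(1-\gamma c_*)}{c_*}=2\big(c_*+c_*^{-1}-1\big)\ge2. \qquad∎
$$

### 3.3. Coordinates near the far-field solution

Write $a=a_*e^u$, $b=b_*e^v$ and $\Theta=\rho\partial_\rho$, and set
$$
w=(w_1,w_2,w_3)=\big(\operatorname{Re}(u+v),\ \operatorname{Im}(v-u),\ \operatorname{Re}(v-u)\big).
$$
The vector $w$ determines $(a,b)$ up to a common phase. System (2.3) becomes
$$
(\rho+1)\Theta u=i\kappa\rho+G_1(w),\qquad(\rho-1)\Theta v=i\kappa\rho+G_2(w). \tag{3.3}
$$
Here $G_1,G_2$ are real-analytic in $(w,\gamma)$ and vanish at $w=0$. For $0<\rho<1$ we obtain a closed system
$$
\Theta w=L(\rho)w+\kappa\,q(\rho)+R(\rho,w),\qquad q=\Big(0,\,\frac{-2\rho}{1-\rho^2},\,0\Big). \tag{3.4}
$$
Its coefficients are analytic for $|\rho|<1$, and $R=O(|w|^2)$ uniformly for $\rho\le\frac12$.

Freezing the coefficients of (3.4) at $\rho=0$ gives the static system. That system conserves $|A|^2-|B|^2=-2N_*z\,e^{w_1}\sinh w_3$, and on the plane $w_3=0$ it is (3.2). The eigenvalues of $L(0)$ are therefore $\ell$, $\bar\ell$ and $-1$.

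None of these is a positive integer, and no two differ by an integer. By the Frobenius method, the real solutions of the linearised system
$$
\Theta W=L(\rho)W+\kappa q(\rho) \tag{3.5}
$$
on $(0,1)$ are
$$
W=\kappa P+\operatorname{Re}(cZ)+dZ_0,\qquad c\in\mathbb C,\ d\in\mathbb R. \tag{3.6}
$$
Here $P$ is analytic with $P(0)=0$, while $Z=\rho^\ell(e+O(\rho))$ and $Z_0=\rho^{-1}(e_0+O(\rho))$ for eigenvectors $e,e_0$ of $L(0)$. All three can be chosen to depend analytically on $\gamma$. The propagator $\mathcal U$ of $\Theta W=LW$ obeys
$$
\|\mathcal U(\rho,\rho')\|\le C(\rho'/\rho)^{1/2},\qquad 0<\rho'\le\rho\le\tfrac12. \tag{3.7}
$$

## 4. The sonic point analysis

We use the following classical theorem of Briot and Bouquet.

**Lemma 4.1.** *Let $H(z,Y,\mu)$ be analytic near the origin, with $H(0,0,\mu)=0$. Suppose that no eigenvalue of $\partial_YH(0,0,0)$ is a positive integer. Then for small $\mu$ the equation $zY'=H(z,Y,\mu)$ has exactly one analytic solution with $Y(0)=0$. It is jointly analytic in $(z,\mu)$.*

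To recall the proof, the $j$-th Taylor coefficient is found by inverting $j-\partial_YH$. After a Taylor polynomial of high degree is subtracted, the remainder is obtained by contraction. If $H$ is affine in $Y$ and $\mu$ is a scalar, the same proof shows that the solution is meromorphic in $\mu$ across isolated resonant values, since only finitely many of the inversions can have poles.

### 4.1. Local existence around the sonic point

Let $\Lambda(\gamma)$ be the real $2\times2$ matrix $\partial G_2/\partial v$ at $u=v=0$. For $\gamma=0$ we have $\theta_*=\frac\pi3$ and $N_*=\frac{\sqrt3}2$. With $\zeta=e^{-i\pi/3}$, the linear parts of $G_1$ and $G_2$ are then
$$
\begin{aligned}
G_1&\approx\zeta(v-u)+i\sqrt3\,\operatorname{Re}\big(pu+(1-p)v\big),\\
G_2&\approx\bar\zeta(v-u)+i\sqrt3\,\operatorname{Re}\big((1-p)u+pv\big).
\end{aligned}\tag{4.1}
$$
So $\Lambda(0)$ has the non-real eigenvalues $\frac12\pm\frac i2\sqrt{3(1+2p)}$.

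Let $\Gamma_0$ be the set of $\gamma<1$ for which $\Lambda(\gamma)$ has an eigenvalue in $\{0,1,2,\dots\}$. Each function $\det(j-\Lambda(\gamma))$ is analytic and nonzero at $\gamma=0$, and locally only finitely many $j$ matter. Hence $\Gamma_0$ has no accumulation point in $(-\infty,1)$.

**Proposition 4.2.** *Let $\gamma\notin\Gamma_0$. There is $\delta>0$ such that, for small $(u_0,\kappa)\in\mathbb R^2$, system (3.3) has a small analytic solution on $[\frac12,1+\delta]$ with $u(1)=u_0$. It depends analytically on $(u_0,\kappa)$ and vanishes when $u_0=\kappa=0$.*

*The points $(w(\frac12),\kappa)$ form an analytic surface $\mathcal A\subset\mathbb R^4$ through $0$. Its tangent plane at $0$ consists of the pairs $(W(\frac12),\kappa)$ for which $W$ solves (3.5) and is analytic at $\rho=1$.*

*Proof.* Since $\Lambda$ is invertible, the condition $i\kappa+G_2=0$ at $\rho=1$ determines $v(1)$ from $(u_0,\kappa)$. Multiply the first equation in (3.3) by $\rho-1$ and apply Lemma 4.1 with $z=\rho-1$. At $u_0=\kappa=0$ the relevant matrix is block triangular, with eigenvalues $0,0$ and those of $\Lambda$. Continuous dependence extends the solutions to $\rho=\frac12$.

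The derivatives of this family in $(u_0,\kappa)$ solve (3.5) and are analytic at $\rho=1$. Conversely, let $W$ be such a solution. Recover $u$ from the linearisation of the first equation in (3.3), with $\operatorname{Im}u(1)=0$. Then $u$ and $v$ are analytic, and the Taylor recursion determines them from $(u(1),\kappa)$.

Finally, $W(\frac12)=0$ and $\kappa=0$ force $W\equiv0$, and hence $u(1)=0$. So the parametrisation is an immersion. ∎

### 4.2. Transversality

**Lemma 4.3.** *There is a set $\Gamma\supset\Gamma_0$, with $0\notin\Gamma$ and no accumulation point in $(-\infty,1)$, such that for $\gamma\notin\Gamma$ neither $P$ nor any $\operatorname{Re}(cZ)$ with $c\ne0$ is analytic at $\rho=1$.*

*Proof.* The case $\gamma=0$ is proved in Appendix A. For general $\gamma\notin\Gamma_0$, let $W^1,W^2$ be the solutions of (3.5) that are analytic at $\rho=1$ and have $(u(1),\kappa)=(1,0)$ and $(0,1)$. By (3.6),
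$$
W^1=\operatorname{Re}(c_1Z)+d_1Z_0,\qquad W^2=P+\operatorname{Re}(c_2Z)+d_2Z_0 .
$$
By the remark after Lemma 4.1, the coefficients are meromorphic functions of $\gamma\in(-\infty,1)$.

The assertion about $Z$ holds exactly when $d_1\neq0$. In that case $P$ is analytic at $\rho=1$ exactly when $d_1c_2-d_2c_1=0$. The meromorphic function $d_1|d_1c_2-d_2c_1|^2$ is nonzero at $\gamma=0$. Let $\Gamma$ be the union of its zeros and $\Gamma_0$. ∎

### 4.3. The singular point at the centre

Write $\rho=\varepsilon z$ and $a,b=\varepsilon^{1/2}z(f\pm ig)(z)$. Let $(\mathcal N_1,\mathcal N_2)$ be the components of $\mathcal N$ in the ansatz (2.1). Then (2.3) becomes
$$
\begin{aligned}
g'+\frac2zg&=\mathcal N_1(f,g)+i\varepsilon\big((\tfrac12-i\kappa)f+zf'\big),\\
f'&=-\mathcal N_2(f,g)-i\varepsilon\big((\tfrac12-i\kappa)g+zg'\big).
\end{aligned}\tag{4.2}
$$

**Lemma 4.4.** *For small $(\varepsilon,\kappa)$, system (4.2) has a unique analytic solution near $z=0$ with $f(0)=1$ and $g(0)=0$. It is analytic in the parameters, $f$ is even, and $g$ is odd. For $\varepsilon=0$ it is real, and it defines a solution of (3.2) with $N\sim z$ and $\theta\sim\frac23z$.*

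*Proof.* Solving for the derivatives gives $zf'=O(z)$ and $zg'=-2g+O(z)$, so Lemma 4.1 applies. The function $\mathcal N_1$ is even in $g$ and $\mathcal N_2$ is odd in $g$, and both are real for real arguments. Uniqueness gives the parity and reality statements. For $\varepsilon=0$ we have $g\sim z/3$, which gives the last claim. ∎

## 5. The centre connection

Fix $\gamma\notin\Gamma$. By Lemmas 3.2 and 4.4, the solution with $\varepsilon=0$ is global and converges to the equilibrium. Let $w_*(z)=(\log(N/N_*),\,\theta_*-\theta,\,0)$ be its coordinates. It is a nonconstant orbit converging to a planar focus with eigenvalues $\ell,\bar\ell$. Therefore
$$
w_*(z)=\operatorname{Re}(c_\infty z^\ell e)+O(z^{-1})\quad\text{as }z\to\infty,\qquad c_\infty\ne0. \tag{5.1}
$$
For $\varepsilon>0$, let $w^{\varepsilon,\kappa}(\rho)$ be the coordinates of the solution from Lemma 4.4.

**Lemma 5.1.** *Let $K>0$. For small $\varepsilon$ and $|\kappa|\le K\varepsilon^{1/2}$, the solution from Lemma 4.4 exists up to $\rho=\frac12$. Uniformly in such $\kappa$,*
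$$
w^{\varepsilon,\kappa}(\tfrac12)=\kappa P(\tfrac12)+\operatorname{Re}\big(c_\infty\varepsilon^{-\ell}Z(\tfrac12)\big)+o(\varepsilon^{1/2}).
$$

*Proof.* Let $W=\kappa P+\operatorname{Re}(c_\infty\varepsilon^{-\ell}Z)$ and $D=w^{\varepsilon,\kappa}-W$. Then $|W|\le C(\varepsilon/\rho)^{1/2}$ on $(0,\frac12]$.

Fix a large $z_0$ and let $\rho_0=\varepsilon z_0$. By continuous dependence in (4.2), the solution exists up to $z_0$ and $w^{\varepsilon,\kappa}(\rho_0)\to w_*(z_0)$ as $\varepsilon\to0$. Also $W(\rho_0)\to\operatorname{Re}(c_\infty z_0^\ell e)$. By (5.1), $|D(\rho_0)|\le Cz_0^{-1}$ for small $\varepsilon$. Here and below $C$ is independent of $z_0$ and $\varepsilon$.

Suppose $|D|\le(\varepsilon/\rho)^{1/2}$ on an interval $[\rho_0,\rho_1]$ with $\rho_1\le\frac12$. There $|R|\le C\varepsilon/\rho$. Duhamel's formula and (3.7) give
$$
|D(\rho)|\le C\Big(\frac{\rho_0}{\rho}\Big)^{1/2}z_0^{-1}+C\int_{\rho_0}^\rho\Big(\frac{\rho'}\rho\Big)^{1/2}\frac{\varepsilon}{\rho'}\,\frac{d\rho'}{\rho'}\le Cz_0^{-1/2}\Big(\frac\varepsilon\rho\Big)^{1/2}.
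$$
For large $z_0$ this improves the assumption, so the estimate holds up to $\rho=\frac12$. Since $z_0$ is arbitrary, the lemma follows. ∎

*Proof of Theorem 2.1.* Choose a smooth submersion $S$ from a neighbourhood of $0\in\mathbb R^4$ to $\mathbb R^2$ whose zero set is $\mathcal A$. By Proposition 4.2 and Lemma 4.3, the real-linear map
$$
\mathbb C\ni c\mapsto dS_0\big(\operatorname{Re}(cZ(\tfrac12)),0\big)\in\mathbb R^2
$$
is an isomorphism. We use it to identify the target of $S$ with $\mathbb C$. The same two results show that $c_0:=dS_0(P(\frac12),1)$ is nonzero.

Put $\varepsilon=e^{-\varphi/\omega}$ and $\kappa=k\varepsilon^{1/2}$, so that $\varepsilon^{-\ell}=\varepsilon^{1/2}e^{i\varphi}$. By Lemma 5.1,
$$
\varepsilon^{-1/2}S\big(w^{\varepsilon,\kappa}(\tfrac12),\kappa\big)=kc_0+c_\infty e^{i\varphi}+o(1)\qquad\text{as }\varphi\to\infty, \tag{5.2}
$$
uniformly for bounded $k$. The left side is continuous in $(k,\varphi)$.

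The main term vanishes at $k_0=|c_\infty/c_0|$ and at the angles $\varphi_0+2\pi j$ defined by $c_\infty e^{i\varphi_0}=-k_0c_0$. Its partial derivatives there are $c_0$ and $-ik_0c_0$, which are linearly independent over $\mathbb R$. So it has nonzero degree on a small disc around each of these zeros. For all large $j$, the left side of (5.2) therefore has a zero in the $j$-th disc, with $k>0$.

At such a zero, $(w^{\varepsilon,\kappa}(\frac12),\kappa)\in\mathcal A$. By uniqueness for (3.4), the solution from the centre agrees up to a constant phase with a solution from Proposition 4.2. The parameters $(u_0,\kappa)$ of the latter tend to zero as $j\to\infty$. ∎

## 6. The far-field connection

*Proof of Theorem 1.1.* For $\rho>1$ put $\varpi=1/\rho$ and $(a,b)=\rho^\lambda(\tilde a,\tilde b)(\varpi)$. Then (2.3) becomes
$$
(1+\varpi)\tilde a'=\lambda\tilde a-\tilde b-iF(\tilde a,\tilde b),\qquad (1-\varpi)\tilde b'=-\lambda\tilde b+\tilde a-iF(\tilde b,\tilde a).
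$$
This system is regular for $|\varpi|<1$, and (2.4) is a nonzero constant solution of it for $\kappa=0$.

By Theorem 2.1 and continuous dependence, for large $j$ the solution $(a_j,b_j)$ extends analytically to $\varpi=0$, with a nonzero value there. Let $\Phi_j$ be the corresponding radial field. It is analytic at the origin by the parity statement in Lemma 4.4, and $|\Phi_j(0)|^2=\nu/\varepsilon_j$. At infinity,
$$
|y|\,|\Phi_j(y)|^2=\tfrac\nu2\big(|\tilde a|^2+|\tilde b|^2\big)\big(1/|y|\big)
$$
has a positive limit. ∎

## 7. Truncation of the self-similar profile

Fix a profile $(\kappa,\Phi)$ and a mass $m$. Let $s=-\log\tau$, $y=x/\tau$ and $\psi=\tau^{-1/2+i\kappa}(\Phi+U)(s,y)$. Then (1.1) reads
$$
\partial_sU=\mathcal LU+\mathcal F(s,U), \tag{7.1}
$$
where
$$
\begin{aligned}
\mathcal LU&=-(\tfrac12-i\kappa)U-(y+\alpha)\cdot\nabla U+i\,D\mathcal N(\Phi)U,\\
\mathcal F(s,U)&=i\big(\mathcal N(\Phi+U)-\mathcal N(\Phi)-D\mathcal N(\Phi)U\big)-ime^{-s}\beta(\Phi+U).
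\end{aligned}
$$
We work on the ball $\mathcal B=\{|y|\le2\}$. On its boundary the matrix $(y+\alpha)\cdot\hat y$ is positive definite. So (7.1) is a symmetric hyperbolic system that needs no boundary condition.

Fix an integer $k\ge3+\|D\mathcal N(\Phi)\|_{L^\infty(\mathcal B)}$. Let $\mathcal H$ be the real Hilbert space obtained by completing the smooth radial fields on $\mathcal B$ in the norm $\|U\|^2=\|\nabla^kU\|_{L^2}^2+\|U\|_{L^2}^2$. By standard linear theory, $\mathcal L$ generates a strongly continuous semigroup $T(s)$ on $\mathcal H$.

### 7.1. The solution inside the cone

**Lemma 7.1.** *There are numbers $\frac12<\mu<\mu_1<1$ and a finite-rank projection $Q$, commuting with $T$, such that $T$ extends to a group on the range of $Q$ and*
$$
\|T(s)(1-Q)\|\le Ce^{-\mu_1s},\qquad\|T(-s)Q\|\le Ce^{\mu s},\qquad s\ge0 .
$$

*Proof.* Differentiate $\partial_sU=\mathcal LU$ $k$ times and integrate by parts. The boundary term has a favourable sign, and we obtain
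$$
\frac d{ds}\|\nabla^kU\|_{L^2}^2\le-2\big(k-1-\|D\mathcal N(\Phi)\|_{L^\infty}\big)\|\nabla^kU\|_{L^2}^2+C\|U\|_{H^k}\|U\|_{H^{k-1}} .
$$
Interpolation and the $L^2$ estimate give $\frac d{ds}\|U\|^2\le-2\|U\|^2+C\|U\|^2_{L^2}$. Hence
$$
\|T(s)U\|^2\le e^{-2s}\|U\|^2+C\int_0^s\|T(s')U\|_{L^2}^2\,ds' .
$$
Along a weakly null sequence the integral tends to zero, by Rellich's theorem and dominated convergence. So the essential norm of $T(s)$ is at most $e^{-s}$.

We now apply the theory of quasi-compact semigroups [EN, Section V.3] to the complexification. For any $\mu'<1$, the spectrum of $\mathcal L$ in $\{\operatorname{Re}\ge-\mu'\}$ consists of finitely many eigenvalues of finite multiplicity. On the complementary spectral subspace, the semigroup is $O(e^{-\mu's})$. Choose $[\mu,\mu_1]\subset(\frac12,1)$ so that no eigenvalue has real part in $[-\mu_1,-\mu]$. Let $Q$ be the spectral projection for the eigenvalues to the right of this strip. ∎

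By density there is a finite-dimensional space $\mathcal W$ of smooth radial fields, supported in $\{|y|<3\}$, which restriction to $\mathcal B$ followed by $Q$ maps isomorphically onto the range of $Q$. Let $J$ be the inverse map.

**Proposition 7.2.** *For every large $s_0$, equation (7.1) has a solution $U\in C([s_0,\infty);\mathcal H)$ with $\|U(s)\|\le e^{-\mu s}$. Its initial value is the restriction of an element $U_0\in\mathcal W$ of size $O(e^{-s_0})$.*

*Proof.* Let $\mathcal X$ be the set of continuous $U$ with $\|U\|_*:=\sup_{s\ge s_0}e^{\mu s}\|U(s)\|\le1$. Since $H^k(\mathcal B)$ is an algebra and $2\mu>1$, for $U,\tilde U\in\mathcal X$ we have
$$
\|\mathcal F(s,U)\|\le Ce^{-s},\qquad\|\mathcal F(s,U)-\mathcal F(s,\tilde U)\|\le Ce^{-s}\|U-\tilde U\|_* .
$$
Define
$$
U_0=-J\int_{s_0}^\infty T(s_0-s')Q\mathcal F\,ds',\qquad \mathcal KU(s)=T(s-s_0)U_0+\int_{s_0}^sT(s-s')\mathcal F\,ds' .
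$$
Then $\|U_0\|\le Ce^{-s_0}$ and $Q\mathcal KU(s)=-\int_s^\infty T(s-s')Q\mathcal F\,ds'$. Lemma 7.1 gives
$$
\|\mathcal KU(s)\|\le Ce^{-s}+Ce^{-s_0}e^{-\mu_1(s-s_0)}\le Ce^{-(1-\mu)s_0}e^{-\mu s}.
$$
The same estimate holds for differences, with an extra factor $\|U-\tilde U\|_*$. For large $s_0$, $\mathcal K$ is therefore a contraction of $\mathcal X$. Its fixed point is the required solution. ∎

### 7.2. The solution outside the cone

The next lemma uses the flux argument from the one-dimensional theory [De, Hu].

**Lemma 7.3.** *Let $(A,B)$ come from a smooth radial solution with compact support in space, and let $M=\int_0^\infty(|A|^2+|B|^2)\,dr$. Consider an outgoing characteristic segment of duration at most $1$, contained in $\{r\ge r_0\}$ with $r_0>0$. Along it,*
$$
|A|\le C\big(1+|A|_{\mathrm{initial}}\big),\qquad C=C(r_0,M,m,\gamma).
$$
*The same bound holds for $B$ along ingoing segments.*

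*Proof.* By (3.1), $M$ is conserved, and the charge to the right of the segment decreases at the rate $2|B|^2$. So $2\int|B|^2dt\le M$ along the segment. By (2.2),
$$
(\partial_t+\partial_r)|A|\le\big(r_0^{-1}+|m|\big)|B|+|\gamma|\,r_0^{-2}|B|^2|A| .
$$
Apply Grönwall's inequality. The argument for $B$ is symmetric. ∎

### 7.3. Proof of Theorem 1.2

Let $\tau_0=e^{-s_0}$. Let $\chi_0$ be a smooth cut-off depending on $|y|$, equal to $1$ on $\mathcal B$ and supported in $\{|y|<3\}$. Set
$$
\psi(-\tau_0,x)=\tau_0^{-\frac12+i\kappa}(\chi_0\Phi+U_0)(x/\tau_0).
$$
These data are smooth, radial and compactly supported. The $H^s$ bounds follow by scaling.

Let $t_*$ be the maximal time of smooth existence. The region $\{r\le2\tau\}$ lies in the domain of dependence of the initial ball. By local uniqueness, $\psi$ agrees there with the solution of Proposition 7.2 as long as $t<\min(t_*,0)$.

Suppose $t_*<0$. Then $\psi$ is bounded on $\{r\le2\tau,\ t<t_*\}$. From any other point, follow the two characteristics backward until they meet $\{r=2\tau\}$ or the initial slice. They remain in $\{r\ge2|t_*|\}$, so Lemma 7.3 bounds $\psi$ there too. A bounded solution of this semilinear symmetric hyperbolic system continues smoothly, which is a contradiction.

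Thus $\psi$ is smooth for $t<0$. Proposition 7.2 and Sobolev embedding give the stated convergence to $\Phi$. Since $\Phi(0)\neq0$, we have $t_*=0$.

Finally, let $0<r_0<\tau_0$ and consider the region $\{-r_0\le t<0,\ r\ge2r_0+t\}$. It contains the backward characteristics of its points down to time $-r_0$, and $r\ge r_0$ on it. By Lemma 7.3, $\psi$ is bounded there. The usual energy estimates on this domain of dependence then bound all derivatives. Hence $\psi$ extends smoothly to $\{t=0,\ x\ne0\}$. ∎

## Appendix A. Proof of transversality for $\gamma=0$

Here $p\in\{0,\frac12\}$, $\omega=\frac{\sqrt{11}}2$ and $\ell^2+\ell+3=0$. Insert (4.1) into (3.3), take the sum and the difference of the two equations, and eliminate $\operatorname{Im}(u+v)$. System (3.5) becomes
$$
\begin{aligned}
(\Theta+1)W_3&=\rho\,\Theta W_1,\\
\Theta W_1-\sqrt3\,W_2&=\rho\,\Theta W_3,\\
(\Theta+1)W_2+\sqrt3\,W_1&=\rho^2\Theta W_2-2\sqrt3\,p\rho W_3-2\kappa\rho .
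\end{aligned}
$$
Both $P$ and $Z$ have the form
$$
(W_1,W_2)=\sum_{j\ge0}X_j\rho^n,\qquad W_3=\sum_{j\ge0}\frac{n}{n+2}X_j^1\rho^{n+1},\qquad n=n_0+2j,
$$
with $X_j=(X_j^1,X_j^2)$. For $P$ we have $n_0=1$ and $X_0=-\frac25(\sqrt3,1)$. For $Z$ we have $n_0=\ell$, and we may take $X_0=(\sqrt3,\ell)$. For $j\ge1$,
$$
\begin{pmatrix}n&-\sqrt3\\ \sqrt3&n+1\end{pmatrix}X_j=(n-2)\begin{pmatrix}1-\frac1n&0\\[2pt] -\frac{2\sqrt3\,p}{n}&1\end{pmatrix}X_{j-1}. \tag{A.1}
$$
Both sides of (A.1) involve invertible matrices for every $j\geq1$.

**Step 1: asymptotics of the coefficients.** Let $\chi=\sqrt{1+2p}$ and
$$
\Omega=\frac{\sqrt3}2\begin{pmatrix}0&1\\-\chi^2&0\end{pmatrix}.
$$
The real matrices $t^\Omega$, $t>0$, form a bounded group of determinant one. By (A.1),
$$
X_j=\Big(I+\frac{\Omega-\frac32}{j}+O(j^{-2})\Big)X_{j-1}.
$$
Consecutive terms of the sequence $j^{3/2}j^{-\Omega}X_j$ thus differ by invertible factors $I+O(j^{-2})$. The sequence converges to a vector $X_\infty\ne0$, which is real in the case of $P$.

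**Step 2: behaviour at the sonic point.** Put $\rho^2=e^{-\epsilon}$ and let $\epsilon\to0^+$. Comparing the series with a Riemann sum gives
$$
\Theta(W_1,W_2)=2\epsilon^{-1/2}\epsilon^{-\Omega}\Big(\int_0^\infty t^{-1/2}t^{\Omega}e^{-t}\,dt\Big)X_\infty+o(\epsilon^{-1/2}).
$$
The integral is a real matrix. It is invertible because the Gamma function has no zeros.

Hence $\Theta P$ is unbounded at $\rho=1$. So is $\Theta\operatorname{Re}(cZ)$, unless $\operatorname{Re}(cX_\infty)=0$. It remains to show that for $Z$ the vectors $\operatorname{Re}X_\infty$ and $\operatorname{Im}X_\infty$ are linearly independent. By Step 1, it suffices to keep $x_j=X_j^2/X_j^1$ in a compact subset of the upper half-plane.

**Step 3: the ratios $x_j$.** By (A.1), with $n=\ell+2j$,
$$
x_j=\frac{n\,x_{j-1}-\sqrt3\,\chi^2+\sqrt3/n}{n+\sqrt3\,x_{j-1}-(1+6p)/n},\qquad x_0=\frac{\ell}{\sqrt3}.
$$
The first step gives
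$$
x_1=\frac{\sqrt3\,(-5+21\sqrt{11}\,i)}{138}\quad(p=0),\qquad x_1=\frac{\sqrt3\,(2+5\sqrt{11}\,i)}{27}\quad(p=\tfrac12).
$$
Let $y_j=(x_j-i\chi)/(x_j+i\chi)$. In both cases $|y_1|<\frac15$. With $\eta=\sqrt3\chi$, the recursion becomes
$$
y_j=\frac{(n-i\eta)\,y_{j-1}+E_+(1-y_{j-1})/n}{n+i\eta+E_-(1-y_{j-1})/n},\qquad E_\pm=\frac{\sqrt3\pm i\chi(1+6p)}{2i\chi}.
$$
The modulus $E=|E_\pm|$ equals $1$ for $p=0$ and $\sqrt{35/8}<2.1$ for $p=\frac12$.

Let $j\ge2$, so that $|n|^2=4j^2-2j+3\ge15$. Since $\operatorname{Im}n=\omega$,
$$
K_j:=|n|\big(|n+i\eta|-|n-i\eta|\big)\ge\frac{2\eta\omega|n|}{\sqrt{|n|^2+\eta^2}}\ge3E .
$$
For the last inequality, the square of the middle expression is at least $\frac{55}2>9$ when $p=0$, and at least $\frac{330}7>\frac{315}8$ when $p=\frac12$.

If $t=|y_{j-1}|\le1$, it follows that
$$
|y_j|-t\le\frac{E(1+t)^2-K_jt}{|n||n+i\eta|-E(1+t)}\le\frac{E}{|n|^2-2E}\le\frac{E}{4j(j-1)} .
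$$
Summing over $j\ge2$, we obtain by induction $|y_j|\le\frac15+\frac E4<\frac34$ for all $j\ge1$. So the $x_j$ stay in a compact subset of the upper half-plane. ∎
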